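\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathfrak G}
\newcommand{\dk}{\frac{\mathrm dk}{(2\pi)^d}}
\newcommand{\bB}{\beta_{\mathrm B}}
\newcommand{\hB}{h_{\mathrm B}}
\newcommand{\bt}{\beta_{\mathrm t}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[First-order transitions in Potts models with few states]{Forbidden color densities and first-order transitions in Potts models with few states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nearest-neighbor $q$-state Potts ferromagnet on $\Z^d$ is expected to have a first-order transition whenever $d\ge3$ and $q\ge3$. Existing proofs require $q$ to be large depending on $d$, or $d$ to be large depending on $q$. We prove that the magnetization and the energy density jump at a common temperature for all such pairs $(d,q)$ except possibly $(3,3)$, $(3,4)$, $(3,5)$ and $(4,3)$. This covers every $q\ge3$ in dimensions $d\ge5$, every $q\ge4$ in dimension four and every $q\ge6$ in dimension three. The proof exhibits an interval around one half which the density of a color cannot enter in any shift-ergodic Gibbs state. As a by-product, the critical coupling of the Ising model on $\Z^3$ is at most $0.2308$.
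\end{abstract}

\maketitle

\section{Introduction}

The order of the phase transition in a given lattice model is a quantitative matter, and rigorous methods have mostly decided it in limiting regimes. The standard test case is the $q$-state Potts ferromagnet on $\Z^d$. In the plane the picture predicted by Baxter~\cite{Baxter} has been confirmed: the transition is continuous for $q\le4$ and discontinuous for $q>4$; see \cite{DST,DGHMT}. For $d\ge3$ a first-order transition has long been expected for every $q\ge3$; see~\cite{Wu}. Two approaches to this conjecture are available. The first treats $1/q$ as a small parameter and applies chessboard estimates~\cite{KS} or Pirogov--Sinai theory~\cite{LMMRS}. It works for $q\ge q_0(d)$. The second, due to Biskup and Chayes~\cite{BC}, compares the model with its mean-field version and works for $d\ge d_0(q)$. It has counterparts for spread-out interactions~\cite{BCC,GM}.

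Both approaches need their parameter to be very small. For example, the error term in~\cite{BC} is of order $1/d$, and it has to be beaten by the mean-field free-energy barrier, which for $q=3$ is about $10^{-3}$. Moreover, since $q_0$ depends on $d$ and $d_0$ depends on $q$, the two results together do not reduce the conjecture to finitely many cases. We know of no earlier proof that reaches a moderate value of $q$ in dimension three, or $q=3$ in a moderate dimension.

Here we prove that the model has a first-order transition for all $d\ge3$ and $q\ge3$ with
\begin{equation}\label{exc}
(d,q)\notin\bigl\{(3,3),\,(3,4),\,(3,5),\,(4,3)\bigr\}.
\end{equation}
In particular, the question is settled in all dimensions $d\ge5$. As in~\cite{BC}, ``first-order transition'' means that there is an inverse temperature $\bt$ at which both the magnetization and the energy density are discontinuous. Two things are not proved. The four pairs in \eqref{exc} remain open. And while we bound the magnetization below $\bt$, we do not show that it vanishes there.

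The proof is a forbidden-gap argument in the sense of Biskup and Koteck\'y~\cite{BK}. They observed that an arbitrary Gibbs state and the torus measure differ only by a factor exponential in the surface. An estimate of volume order obtained from reflection positivity therefore constrains every shift-ergodic state. (Hadas and Peled~\cite{HP} later extended the chessboard estimate itself to periodic Gibbs states.) In~\cite{BK} the estimate is a contour bound, which is of use only when contours are very rare. We transfer instead a version of the Gaussian domination of Fr\"ohlich, Simon and Spencer~\cite{FSS}, in which the shift of the spins is replaced by a rotation. This needs no small parameter. It shows that, for $\beta$ above an explicit value $\beta_*$, no color has density close to $1/2$ in any shift-ergodic state.

A gap alone does not force a jump, since a color could acquire the majority before the gap opens. We exclude this by comparing the set of sites of one color with an Ising model in a negative field. The comparison shows that no color has a majority below an explicit value $\bB$. The Ising model in question is the one used by Bencs, Borb\'enyi and Csikv\'ari~\cite{BBC} on locally tree-like graphs, and $\bB$ is the transition point on random $2d$-regular graphs~\cite{GSVY}. Everything then comes down to the inequality $\beta_*<\bB$, which holds under \eqref{exc}.

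The model and the theorems are presented in Sect.~\ref{sec2}, and the proofs in Sect.~\ref{sec3}. Sect.~\ref{sec4} applies the gap to the Ising model and to the Potts model in a field. The inequality $\beta_*<\bB$ is checked in the Appendix (Sect.~\ref{sec5}).

\section{Main result}\label{sec2}

We first fix the notation and state the torus inequality on which the paper rests. The results about infinite-volume states follow in Sect.~\ref{sec2.3}.

\subsection{Model of interest}\label{sec2.1}
Throughout, $d\ge3$ and $q\ge2$ are integers, $\beta>0$ and $h\in\R$. The spins $\sigma_x$, $x\in\Z^d$, take values in the set of colors $\{1,\dots,q\}$, and $n_x$ is the indicator of $\sigma_x=1$. We put
\[
v=e^\beta-1,\qquad K(a,b)=1+v\,\delta_{a,b}.
\]
The formal Boltzmann weight is
\begin{equation}\label{weight}
\prod_{\langle x,y\rangle}K(\sigma_x,\sigma_y)\prod_xe^{hn_x},
\end{equation}
where $\langle x,y\rangle$ runs over unordered nearest-neighbor pairs. Let $\GG_{\beta,h}$ be the corresponding set of Gibbs (DLR) states~\cite{Georgii}. The shifts are $(\tau_x\sigma)_y=\sigma_{x+y}$. For a shift-invariant state $\mu$ we write $\rho_\mu=\mu(n_0)$ for the density of color~$1$.

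Let $\Lambda_L=\{0,\dots,L-1\}^d$, and let $\T_L$ be the torus on this set of sites. We always take $L\ge4$ even. The weight \eqref{weight} defines on $\T_L$ a partition function $Z_L$ and a probability measure $\PP_{L,\beta,h}$, with expectation $\E_{L,\beta,h}$. The pressure is $p(\beta,h)=\lim_{L\to\infty}L^{-d}\log Z_L$.

At $h=0$ we use the free and wired random-cluster measures $\phi^0_\beta$ and $\phi^1_\beta$, with cluster weight $q$ and edge parameter $1-e^{-\beta}$. The following facts are standard; see \cite[Chapters~4 and~5]{Grimmett} and~\cite{GHM}.
\begin{enumerate}
\item[(F1)] Both measures are shift invariant, satisfy the FKG inequality and have at most one infinite cluster. Moreover, $\phi^1_\beta$ dominates $\phi^0_\beta$, and $\phi^0_\beta(x\leftrightarrow y)$ is the supremum of the connection probabilities in finite boxes with free boundary conditions.
\item[(F2)] The \emph{magnetization} $m(\beta)=\phi^1_\beta(0\leftrightarrow\infty)$ is non-decreasing and right continuous, and tends to $1$ as $\beta\to\infty$.
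\item[(F3)] Give color $j$ to the infinite cluster of $\phi^1_\beta$, if there is one, and independent uniform colors to the finite clusters. The result is a shift-ergodic state $\mu^j_\beta\in\GG_{\beta,0}$.
\item[(F4)] The function $p(\cdot,0)$ is differentiable at $\beta$ if and only if $\phi^0_\beta=\phi^1_\beta$.
\end{enumerate}

\subsection{Gaussian domination}\label{sec2.2}
Define $S=S(\beta)>0$ by
\begin{equation}\label{S}
1+S^2=(1+v)\Bigl(1+\frac v{q-1}\Bigr).
\end{equation}
This is a continuous function of $\beta$ that increases from $0$ to $\infty$. Reflection positivity enters the paper only through the following inequality.

\begin{theorem}[Gaussian domination with rotations]\label{T:GD}
For every $u\colon\T_L\to\R$,
\begin{equation}\label{GD}
\E_{L,\beta,h}\biggl(\,\prod_{\langle x,y\rangle}\Bigl[\cos(u_x-u_y)+S\,(n_x-n_y)\sin(u_x-u_y)\Bigr]\biggr)\le1.
\end{equation}
\end{theorem}

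Note that each factor is symmetric in $x$ and $y$. The proof, given in Sect.~\ref{sec3.1}, follows the scheme of~\cite{FSS,FILS}. What is new, as far as we know, is the choice of the perturbation.

\subsection{Main theorems}\label{sec2.3}
Let
\begin{equation}\label{W}
W_d=\int_{[-\pi,\pi]^d}\Bigl(1-\frac1d\sum_{i=1}^d\cos k_i\Bigr)^{-1}\dk
\end{equation}
be the Green function of the simple random walk at the origin. It is finite because $d\ge3$. Define $\beta_*$ by $S(\beta_*)^2=2W_d/(d-1)$, and set
\begin{equation}\label{gamma}
\gamma(\beta)=\Bigl(1-\frac{2W_d}{(d-1)S(\beta)^2}\Bigr)^{1/2},\qquad\beta>\beta_*.
\end{equation}
The function $\gamma$ is positive, continuous and increasing.

\begin{theorem}[Forbidden gap]\label{T:gap}
Let $d\ge3$, $q\ge2$, $\beta>0$ and $h\in\R$. Every shift-ergodic $\mu\in\GG_{\beta,h}$ satisfies
\begin{equation}\label{gap}
\rho_\mu(1-\rho_\mu)\le\frac{W_d}{2(d-1)S(\beta)^2}.
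\end{equation}
In particular, $|2\rho_\mu-1|\ge\gamma(\beta)$ whenever $\beta>\beta_*$.
\end{theorem}

For $q\ge3$ define the \emph{Bethe point} $\bB$ by
\begin{equation}\label{bB}
e^{\bB}=\frac{q-2}{(q-1)^{1-1/d}-1}.
\end{equation}

\begin{theorem}[First-order transition]\label{T:main}
Let $d\ge3$ and $q\ge3$ obey \eqref{exc}. Then $\beta_*<\bB$, the number $\gamma_0=\gamma(\bB)$ exceeds $0.06$, and there is $\bt\in[\bB,\infty)$ with the following properties:
\begin{enumerate}
\item The magnetization jumps at $\bt$:
\[
m(\bt)-\lim_{\beta\uparrow\bt}m(\beta)\ge\frac q{q-1}\,\gamma_0.
\]
\item The energy density jumps at $\bt$, that is, $p(\cdot,0)$ is not differentiable there. Equivalently, $\phi^0_{\bt}\ne\phi^1_{\bt}$.
\item The set $\GG_{\bt,0}$ contains at least $q+1$ shift-ergodic states. In $\mu^j_{\bt}$, $j=1,\dots,q$, color $j$ has density at least $(1+\gamma_0)/2$. In a further state, every color has density at most $(1-\gamma_0)/2$.
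\end{enumerate}
\end{theorem}

\begin{remark}
Let $\beta_{\mathrm c}=\inf\{\beta\colon m(\beta)>0\}$. Clearly $\bt\ge\beta_{\mathrm c}$. By part~(2), equality would follow from the conjecture that $\phi^0_\beta=\phi^1_\beta$ for all $\beta>\beta_{\mathrm c}$. We neither use nor prove that conjecture.
\end{remark}

\section{Proofs of main results}\label{sec3}

Sect.~\ref{sec3.1} contains the proof of Theorem~\ref{T:GD} and three lemmas, each valid for all shift-invariant Gibbs states. The main theorems are deduced from them in Sect.~\ref{sec3.2}.

\subsection{Technical lemmas}\label{sec3.1}
The definition \eqref{S} is designed to make a certain complex extension of the matrix $K$ positive semidefinite.

\begin{proof}[Proof of Theorem~\ref{T:GD}]
Write $n(a)=\delta_{a,1}$ and consider the Hermitian $q\times q$ matrix
\[
M(a,b)=K(a,b)-\mathrm iS\bigl(n(a)-n(b)\bigr).
\]
Let $z\in\mathbb C^q$ and $w=z_2+\dots+z_q$. Since $\sum_{j\ge2}|z_j|^2\ge|w|^2/(q-1)$, we have
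\[
\sum_{a,b}\bar z_aM(a,b)z_b\ge(1+v)|z_1|^2+\Bigl(1+\frac v{q-1}\Bigr)|w|^2+2\operatorname{Re}\bigl[(1-\mathrm iS)\bar z_1w\bigr].
\]
By \eqref{S}, $|1-\mathrm iS|^2$ equals the product of the two diagonal coefficients, so the right-hand side is non-negative. Hence $M(a,b)=\sum_{j=1}^qg_j(a)\overline{g_j(b)}$ for some complex functions $g_j$.

For $t\in\R$ put
\[
K_t(a,b)=\operatorname{Re}\bigl[e^{\mathrm it}M(a,b)\bigr]=K(a,b)\cos t+S\bigl(n(a)-n(b)\bigr)\sin t.
\]
Let $\psi_1(a,s),\dots,\psi_{2q}(a,s)$ be the real and imaginary parts of the numbers $e^{\mathrm is}g_j(a)$. Then
\begin{equation}\label{Gram}
K_{s-s'}(a,b)=\sum_{\alpha=1}^{2q}\psi_\alpha(a,s)\,\psi_\alpha(b,s').
\end{equation}
Define
\[
Z(u)=\sum_\sigma\prod_{\langle x,y\rangle}K_{u_x-u_y}(\sigma_x,\sigma_y)\prod_xe^{hn_x}.
\]
If $u$ is constant, then $Z(u)=Z_L$. Since $K(a,b)=1$ whenever $n(a)\ne n(b)$, the left-hand side of \eqref{GD} equals $Z(u)/Z_L$.

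Let $\theta$ be a reflection of $\T_L$ in a coordinate plane through midpoints of bonds. It exchanges two halves $\T^+$ and $\T^-$, and every bond between the halves has the form $\langle x,\theta x\rangle$. Insert \eqref{Gram} on each of these bonds and sum over the spins in the two halves separately. This gives
\[
Z(u)=\sum_{\boldsymbol\alpha}F_{\boldsymbol\alpha}(u)\,F_{\boldsymbol\alpha}(u\circ\theta),
\]
where $\boldsymbol\alpha$ assigns an index to every crossing bond, and $F_{\boldsymbol\alpha}(u)$ is real and depends only on the restriction of $u$ to $\T^+$. Let $u^\pm$ be the $\theta$-symmetric function that agrees with $u$ on $\T^\pm$. The Cauchy--Schwarz inequality yields
\begin{equation}\label{CS}
Z(u)^2\le Z(u^+)Z(u^-).
\end{equation}

Now restrict attention to functions with values in a fixed finite subset of $\R$. Among the maximizers of $|Z|$, choose $u$ with the smallest number $N(u)$ of bonds on which $u_x\ne u_y$. Suppose $N(u)>0$, and let the plane of $\theta$ bisect one such bond. By \eqref{CS}, both $u^+$ and $u^-$ are maximizers. But $N(u^+)+N(u^-)<2N(u)$, a contradiction. So $u$ is constant and the maximum equals $Z_L$. As the finite set was arbitrary, \eqref{GD} follows.
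\end{proof}

The first lemma is the comparison with the torus from \cite[Lemma~3.4]{BK}, combined with Jensen's inequality.

\begin{lemma}\label{L:transfer}
Let $f>0$ be a function of the spins in $\Lambda_\ell$. For $L$ divisible by $2\ell$, put
\[
F_L=\prod_{z\in\Lambda_{L/\ell}}f\circ\tau_{\ell z}.
\]
If $\E_{L,\beta,h}(F_L)\le1$ for all large such $L$, then $\mu(\log f)\le0$ for every shift-invariant $\mu\in\GG_{\beta,h}$.
\end{lemma}

\begin{proof}
Let $\PP^{\mathrm{free}}$ be the measure on $\Lambda_L$ with free boundary conditions. A boundary condition adds $2dL^{d-1}$ bonds to $\Lambda_L$, and closing the box into a torus adds $dL^{d-1}$ bonds. Each added bond contributes a factor in $[1,e^\beta]$. By the DLR equation, every configuration $s$ on $\Lambda_L$ thus satisfies
\[
\mu(\sigma_{\Lambda_L}=s)\le e^{2\beta dL^{d-1}}\,\PP^{\mathrm{free}}(s)\le e^{3\beta dL^{d-1}}\,\PP_{L,\beta,h}(s).
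\]
The function $F_L$ is positive and depends only on the spins in $\Lambda_L$. Shift invariance and Jensen's inequality give
\[
(L/\ell)^d\,\mu(\log f)=\mu(\log F_L)\le\log\mu(F_L)\le3\beta dL^{d-1}.
\]
Divide by $L^d$ and let $L\to\infty$.
\end{proof}

We next turn \eqref{GD} into an infrared bound. Let $e_1,\dots,e_d$ be the coordinate vectors and put
\[
\varepsilon_i(k)=2(1-\cos k_i),\qquad\varepsilon(k)=\sum_{i=1}^d\varepsilon_i(k).
\]
For a shift-invariant $\mu$, Bochner's theorem provides a positive measure $\nu$ on $(\R/2\pi\Z)^d$ such that
\[
\mu(n_xn_y)-\rho_\mu^2=\int e^{\mathrm ik\cdot(x-y)}\,\nu(\mathrm dk).
\]

\begin{lemma}\label{L:IR}
Let $\mu\in\GG_{\beta,h}$ be shift invariant, and let
\[
A_i=S^{-2}+\mu\bigl((n_0-n_{e_i})^2\bigr),\qquad i=1,\dots,d.
\]
Then, as an inequality between measures,
\begin{equation}\label{IR}
\varepsilon(k)^2\,\nu(\mathrm dk)\le\sum_{i=1}^dA_i\,\varepsilon_i(k)\,\dk.
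\end{equation}
\end{lemma}

\begin{proof}
Let $u\colon\Z^d\to\R$ have finite support. After a shift we may assume that the support lies in $\{1,\dots,\ell-2\}^d$ for some $\ell$. Abbreviate $t_{xy}=u_x-u_y$ and $D_{xy}=n_x-n_y$. For $\lambda\in\R$ define
\[
R_\lambda=\prod_{\langle x,y\rangle}\bigl[\cos(\lambda t_{xy})+SD_{xy}\sin(\lambda t_{xy})\bigr],\qquad f_\lambda=\tfrac12(R_\lambda+R_{-\lambda}).
\]
Only bonds inside $\Lambda_\ell$ contribute, and $f_\lambda>0$ for small $\lambda$.

Expand the product $\prod_zf_\lambda\circ\tau_{\ell z}$ from Lemma~\ref{L:transfer}. The result is the average, over all choices of signs $s_z=\pm1$, of the product in \eqref{GD} for the function $x\mapsto\lambda\sum_zs_zu_{x-\ell z}$. Its torus expectation is therefore at most one, and Lemma~\ref{L:transfer} gives $\mu(\log f_\lambda)\le0$.

The average over the sign of $\lambda$ has removed the odd orders from $f_\lambda$. With $X=\sum_{\langle x,y\rangle}t_{xy}D_{xy}$, we have, uniformly in the configuration,
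\[
\log f_\lambda=\frac{\lambda^2}2\Bigl[S^2X^2-\sum_{\langle x,y\rangle}t_{xy}^2\bigl(S^2D_{xy}^2+1\bigr)\Bigr]+O(\lambda^4).
\]
Letting $\lambda\to0$, we obtain
\begin{equation}\label{quad}
\mu(X^2)\le\sum_{i=1}^dA_i\sum_x(u_x-u_{x+e_i})^2.
\end{equation}
Now $X=\sum_x(-\Delta u)_x(n_x-\rho_\mu)$, where $\Delta$ is the lattice Laplacian. In terms of $\hat u(k)=\sum_xu_xe^{\mathrm ik\cdot x}$, the bound \eqref{quad} reads
\[
\int|\hat u|^2\varepsilon^2\,\mathrm d\nu\le\int|\hat u|^2\sum_{i=1}^dA_i\varepsilon_i\,\dk.
\]
Both sides are real symmetric quadratic forms in $u$, so the inequality extends to complex $u$. Every continuous non-negative function is a uniform limit of functions of the form $|\hat u|^2$, and \eqref{IR} follows.
\end{proof}

The last lemma determines a region in which color $1$ cannot have a majority. Put
\begin{equation}\label{hB}
\beta'=\log\Bigl(1+\frac v{q-1}\Bigr),\qquad\hB(\beta)=\log(q-1)-d(\beta-\beta').
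\end{equation}
For $q\ge3$ the function $\hB$ is strictly decreasing. Solving $\hB(\beta)=0$ for $e^\beta$ gives \eqref{bB}, so $\hB(\beta)>0$ exactly when $\beta<\bB$.

\begin{lemma}\label{L:Bethe}
If $h<\hB(\beta)$, then $\rho_\mu\le1/2$ for every shift-invariant $\mu\in\GG_{\beta,h}$.
\end{lemma}

\begin{proof}
We merge the colors $2,\dots,q$, as in the fuzzy Potts model~\cite{MV}, and factor out an Ising weight, as in~\cite{BBC}. Let $Q=q-1$. For a finite graph $G=(V,E)$, let $Y(G)$ be the sum of $\prod_{\langle x,y\rangle\in E}K(\sigma_x,\sigma_y)$ over all colorings of $V$ with $Q$ colors. Set
\[
\Psi(G)=Y(G)\,Q^{-|V|}e^{-\beta'|E|}.
\]
Adding an isolated vertex leaves $\Psi$ unchanged. Adding an edge $\langle x,y\rangle$ multiplies $Y$ by $1+v\,\PP_G(\sigma_x=\sigma_y)$, where $\PP_G$ is the $Q$-state Potts measure on $G$. By the random-cluster representation, $\PP_G(\sigma_x=\sigma_y)\ge1/Q$, so this factor is at least $e^{\beta'}$. Thus $\Psi$ is non-decreasing under inclusion of graphs.

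Fix $h'\le\hB(\beta)$. Under $\PP_{L,\beta,h'}$, the probability of a given family $(n_x)$ is proportional to
\[
\Psi(G_n)\prod_{\langle x,y\rangle}e^{\beta n_xn_y+\beta'(1-n_x)(1-n_y)}\prod_xe^{h'n_x}Q^{1-n_x},
\]
where $G_n$ is the subgraph of $\T_L$ induced by $\{x\colon n_x=0\}$. In the variables $s_x=2n_x-1$, this is proportional to
\[
\Psi(G_n)\exp\Bigl\{\frac{\beta+\beta'}4\sum_{\langle x,y\rangle}s_xs_y+\frac{h'-\hB(\beta)}2\sum_xs_x\Bigr\}.
\]
The exponential is the weight of a ferromagnetic Ising model in a non-positive field; write $\langle\cdot\rangle$ for its expectation. The factor $\Psi(G_n)$ is a non-increasing function of $s$. By the FKG inequality,
\[
\E_{L,\beta,h'}(s_x)=\frac{\langle s_x\Psi\rangle}{\langle\Psi\rangle}\le\langle s_x\rangle\le0.
\]
With $\eta=\hB(\beta)-h>0$, it follows that
\[
\log\E_{L,\beta,h}\Bigl(e^{\eta\sum_x(n_x-1/2)}\Bigr)=\int_h^{\hB(\beta)}\sum_x\E_{L,\beta,h'}\bigl(n_x-\tfrac12\bigr)\,\mathrm dh'\le0.
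\]
Now apply Lemma~\ref{L:transfer} with $\ell=1$ and $f=e^{\eta(n_0-1/2)}$.
\end{proof}

\subsection{Proofs of Theorems~\ref{T:gap} and~\ref{T:main}}\label{sec3.2}
The right-hand side of \eqref{IR} still involves nearest-neighbor correlations of $\mu$. We eliminate them by a second sum rule. A similar device is used for quantum spins in~\cite{DLS,KLS}.

\begin{proof}[Proof of Theorem~\ref{T:gap}]
Since $\mu$ is shift ergodic, the mean ergodic theorem gives $\nu(\{0\})=0$. As $\varepsilon$ vanishes only at $k=0$, Lemma~\ref{L:IR} implies
\begin{equation}\label{IR2}
\nu(\mathrm dk)\le\sum_{i=1}^dA_i\,\frac{\varepsilon_i(k)}{\varepsilon(k)^2}\,\dk.
\end{equation}
Symmetry under permutations of the coordinates yields
\[
\int\frac{\varepsilon_i}{\varepsilon}\,\dk=\frac1d,\qquad\int\frac{\varepsilon_i}{\varepsilon^2}\,\dk=\frac1d\int\frac1\varepsilon\,\dk=\frac{W_d}{2d^2}.
\]
Let $A=\frac1d\sum_iA_i$. Integrating $\varepsilon$ against \eqref{IR2}, we get
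\[
d\,(A-S^{-2})=\sum_{i=1}^d\mu\bigl((n_0-n_{e_i})^2\bigr)=\int\varepsilon\,\mathrm d\nu\le A,
\]
and hence $A\le\frac d{d-1}S^{-2}$. Integrating the constant function, we get
\[
\rho_\mu(1-\rho_\mu)=\int\mathrm d\nu\le\frac{AW_d}{2d}\le\frac{W_d}{2(d-1)S^2}.
\]
This is \eqref{gap}. The last claim follows from $(2\rho_\mu-1)^2=1-4\rho_\mu(1-\rho_\mu)$.
\end{proof}

We record one more consequence of \eqref{IR2}. Let $N^j_\ell$ be the fraction of sites of $\Lambda_\ell$ that have color $j$. Since $A_i\le1+S^{-2}$, and since all colors play the same role at $h=0$, every shift-ergodic $\mu\in\GG_{\beta,0}$ with $\beta\ge\beta_*$ satisfies
\begin{equation}\label{var}
\Var_\mu(N^j_\ell)\le\delta_\ell:=\bigl(1+S(\beta_*)^{-2}\bigr)\int\Bigl|\ell^{-d}\sum_{x\in\Lambda_\ell}e^{\mathrm ik\cdot x}\Bigr|^2\frac1{\varepsilon(k)}\,\dk
\end{equation}
for $j=1,\dots,q$. The number $\delta_\ell$ does not depend on $\beta$, and $\delta_\ell\to0$ as $\ell\to\infty$ by dominated convergence.

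\begin{proof}[Proof of Theorem~\ref{T:main}]
The bounds $\beta_*<\bB$ and $\gamma_0>0.06$ are Proposition~\ref{P:num}. By (F3), the density of color $1$ in $\mu^1_\beta$ is
\[
\rho(\beta)=\frac1q+\frac{q-1}q\,m(\beta),
\]
and each other color has density $(1-m(\beta))/q\le\rho(\beta)$. Define
\[
\bt=\inf\{\beta\colon\rho(\beta)>1/2\}.
\]
Then $\bt<\infty$ by (F2), and $\bt\ge\bB>\beta_*$ by Lemma~\ref{L:Bethe}.

Theorem~\ref{T:gap} gives $\rho(\beta)\le(1-\gamma(\beta))/2$ for $\beta_*<\beta<\bt$, and $\rho(\beta)\ge(1+\gamma(\beta))/2$ for $\beta>\bt$. Since $\rho$ is right continuous and $\gamma(\bt)\ge\gamma_0$,
\begin{equation}\label{jump}
\rho(\bt-)\le\frac{1-\gamma_0}2,\qquad\rho(\bt)\ge\frac{1+\gamma_0}2.
\end{equation}
This proves~(1).

For (2), we note that (F1) and (F3) give
\[
\mu^1_\beta(\sigma_x=\sigma_y)=\frac1q+\frac{q-1}q\,\phi^1_\beta(x\leftrightarrow y),\qquad\sum_{j=1}^q\mu^1_\beta(\sigma_0=j)^2=\frac1q+\frac{q-1}q\,m(\beta)^2.
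\]
Subtract these identities and average over $x,y\in\Lambda_\ell$. The left-hand side becomes $\sum_j\Var_{\mu^1_\beta}(N^j_\ell)$. Using \eqref{var} and $\phi^0_\beta(x\leftrightarrow y)\le\phi^1_\beta(x\leftrightarrow y)$, we obtain
\begin{equation}\label{conn}
\ell^{-2d}\sum_{x,y\in\Lambda_\ell}\phi^0_\beta(x\leftrightarrow y)\le m(\bt-)^2+\frac{q^2}{q-1}\,\delta_\ell,\qquad\beta_*<\beta<\bt.
\end{equation}
By (F1), $\phi^0_\beta(x\leftrightarrow y)$ is a supremum of continuous functions of $\beta$, hence lower semicontinuous. So \eqref{conn} also holds at $\beta=\bt$. The FKG inequality and uniqueness of the infinite cluster bound each term on the left from below by $\phi^0_{\bt}(0\leftrightarrow\infty)^2$. Letting $\ell\to\infty$ and using~(1), we find
\[
\phi^0_{\bt}(0\leftrightarrow\infty)\le m(\bt-)<m(\bt)=\phi^1_{\bt}(0\leftrightarrow\infty).
\]
Thus $\phi^0_{\bt}\ne\phi^1_{\bt}$, and (F4) completes the proof of~(2).

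The claim in (3) about the states $\mu^j_{\bt}$ follows from \eqref{jump} and symmetry. Let $\bar\mu$ be a subsequential weak limit of $\mu^1_\beta$ as $\beta\uparrow\bt$. This is a shift-invariant element of $\GG_{\bt,0}$, and $\bar\mu(\sigma_0=j)\le(1-\gamma_0)/2$ for every $j$. The bound \eqref{var} concerns local functions and so passes to $\bar\mu$. Hence $\lim_{\ell\to\infty}N^j_\ell$ is $\bar\mu$-almost surely equal to $\bar\mu(\sigma_0=j)$. Almost every ergodic component of $\bar\mu$ therefore has these same densities, and it belongs to $\GG_{\bt,0}$ by \cite[Chapter~14]{Georgii}. Any such component is the required further state.
\end{proof}

\section{Applications}\label{sec4}

Theorem~\ref{T:gap} allows $q=2$ and $h\ne0$. We describe what it gives in these two situations.

\subsection{Ising model}
For $q=2$ and $h=0$ the model is the Ising ferromagnet with weight $\exp\{J\sum_{\langle x,y\rangle}s_xs_y\}$, where $s_x=\pm1$ and $J=\beta/2$. Let $J_{\mathrm c}(d)$ be its critical coupling.

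\begin{theorem}
For every $d\ge3$,
\[
J_{\mathrm c}(d)\le\frac14\log\Bigl(1+\frac{2W_d}{d-1}\Bigr).
\]
\end{theorem}

\begin{proof}
Here $S^2=e^{4J}-1$, so $\beta>\beta_*$ whenever $J$ exceeds the stated value. Theorem~\ref{T:gap} then excludes $\rho_\mu=1/2$ for $\mu=\mu^1_\beta$, which means that $m(\beta)>0$.
\end{proof}

In dimension three this reads $J_{\mathrm c}<0.2308$. The usual infrared bound~\cite{FSS} gives $J_{\mathrm c}\le W_3/6=0.2527\ldots$, and simulations~\cite{FXL} give $J_{\mathrm c}\approx0.22165$.

\subsection{Potts model in a field}
The transition of Theorem~\ref{T:main} is expected to continue into the region $h>0$, where it breaks no symmetry. The next result shows that jumps do occur in this region for all pairs covered by that theorem.

\begin{theorem}
Let $d\ge3$, $q\ge3$ and $\beta>\beta_*$. There is $h_{\mathrm t}\ge\hB(\beta)$ at which the derivative of $p(\beta,\cdot)$ jumps by at least $\gamma(\beta)$. If \eqref{exc} holds, then $h_{\mathrm t}>0$ for all $\beta$ in the non-empty interval $(\beta_*,\bB)$.
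\end{theorem}

\begin{proof}
The function $p(\beta,\cdot)$ is convex, and each of its one-sided derivatives at $h$ equals $\rho_\mu$ for some shift-ergodic $\mu\in\GG_{\beta,h}$; see \cite[Chapter~16]{Georgii}. By Theorem~\ref{T:gap}, these derivatives stay at distance at least $\gamma(\beta)/2$ from $1/2$. They are at most $1/2$ for $h<\hB(\beta)$, by Lemma~\ref{L:Bethe}. They tend to $1$ as $h\to\infty$, by the single-site DLR equation. Now let $h_{\mathrm t}$ be the infimum of those $h$ at which the right derivative exceeds $1/2$.
\end{proof}

\section{Appendix}\label{sec5}

It remains to compare the two explicit temperatures.

\begin{proposition}\label{P:num}
If $d\ge3$ and $q\ge3$ obey \eqref{exc}, then $\beta_*<\bB$ and $\gamma(\bB)>0.06$.
\end{proposition}

The only numerical input is the value of the integral \eqref{W} in four dimensions $d=3,4,5,6$. These are classical constants \cite{Watson,Montroll}; see also~\cite{HSS}. We use
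\begin{equation}\label{Wnum}
W_3<1.5164,\qquad W_4<1.2395,\qquad W_5<1.1564,\qquad W_6<1.1170.
\end{equation}

\begin{proof}
Put $\Gamma(d,q)=\frac12(d-1)S(\bB)^2$. By \eqref{gamma}, it suffices to show that
\begin{equation}\label{goal}
1-\frac{W_d}{\Gamma(d,q)}>0.004.
\end{equation}
At $\beta=\bB$ we have $e^{\beta-\beta'}=(q-1)^{1/d}$. With $a=\frac12\log(q-1)$, formulas \eqref{S} and \eqref{bB} therefore give
\begin{equation}\label{sinh}
1+S(\bB)^2=\frac{e^{2\bB}}{(q-1)^{1/d}}=\biggl(\frac{\sinh a}{\sinh\bigl((1-1/d)a\bigr)}\biggr)^2.
\end{equation}
The right-hand side increases with $a$, because $x\coth x$ is increasing on $(0,\infty)$. So in each dimension it is enough to treat the smallest $q$ allowed by \eqref{exc}.

For $d\le5$ we evaluate \eqref{sinh} directly:
\[
\begin{array}{c|c|c|c|c}
(d,q)&e^{\bB}&(q-1)^{1/d}&\Gamma(d,q)&W_d\\\hline
(3,6)&2.078982\ldots&1.709975\ldots&>1.5276&<1.5164\\
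(4,4)&1.563101\ldots&1.316074\ldots&>1.2847&<1.2395\\
(5,3)&1.349343\ldots&1.148698\ldots&>1.1700&<1.1564
\end{array}
\]
In each row the left-hand side of \eqref{goal} exceeds $0.007$.

Now let $d\ge6$ and $q=3$, so that $0.1201<a^2<0.1202$. For $0<x\le a$ we have
\[
\coth x\ge\frac1x+\frac x3-\frac{x^3}{45}\ge\frac1x+0.33\,x.
\]
Hence
\[
\log\bigl(1+S(\bB)^2\bigr)=2\int_{(1-1/d)a}^a\coth x\,\mathrm dx\ge2\log\frac d{d-1}+0.039\,\frac{2d-1}{d^2}.
\]
Using $e^y\ge1+y$, we get $S(\bB)^2\ge1.039\,(2d-1)/(d-1)^2$, and so
\begin{equation}\label{low}
\Gamma(d,3)\ge1.039\,\frac{2d-1}{2d-2}>1.039+\frac1{2d}.
\end{equation}

To bound $W_d$, let $k_1,\dots,k_d$ be independent uniform angles and let $\xi_d=\frac1d\sum_i\cos k_i$. This variable is symmetric, with second moment $1/(2d)$. Therefore
\[
W_d=\E\Bigl(\frac1{1-\xi_d^2}\Bigr)=1+\frac1{2d}+\E\,\varphi(\xi_d),\qquad\varphi(x)=\frac{x^4}{1-x^2}.
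\]
The function $\varphi(x)=\sum_{j\ge2}x^{2j}$ is convex on $(-1,1)$. Also, $\xi_d$ is the average, over all six-element sets of indices, of variables distributed as $\xi_6$. Jensen's inequality and \eqref{Wnum} give
\[
W_d-1-\frac1{2d}\le W_6-1-\frac1{12}<0.034.
\]
Together with \eqref{low}, this shows that the left-hand side of \eqref{goal} is at least $0.005/(1.039+\frac1{12})>0.004$.
\end{proof}

\begin{remark}
The inequality $\beta_*<\bB$ is false for the four excluded pairs, since $\Gamma(3,5)=1.454\ldots<W_3$ and $\Gamma(4,3)=1.213\ldots<W_4$. These cases require more than the estimates of this paper.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Baxter} R.J.~Baxter, \emph{Potts model at the critical temperature}, J. Phys. C \textbf{6} (1973), L445--L448.

\bibitem{BBC} F.~Bencs, M.~Borb\'enyi and P.~Csikv\'ari, \emph{Random cluster model on regular graphs}, Commun. Math. Phys. \textbf{399} (2023), 203--248.

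\bibitem{BC} M.~Biskup and L.~Chayes, \emph{Rigorous analysis of discontinuous phase transitions via mean-field bounds}, Commun. Math. Phys. \textbf{238} (2003), 53--93.

\bibitem{BCC} M.~Biskup, L.~Chayes and N.~Crawford, \emph{Mean-field driven first-order phase transitions in systems with long-range interactions}, J. Stat. Phys. \textbf{122} (2006), 1139--1193.

\bibitem{BK} M.~Biskup and R.~Koteck\'y, \emph{Forbidden gap argument for phase transitions proved by means of chessboard estimates}, Commun. Math. Phys. \textbf{264} (2006), 631--656.

\bibitem{DGHMT} H.~Duminil-Copin, M.~Gagnebin, M.~Harel, I.~Manolescu and V.~Tassion, \emph{Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021), 1363--1413.

\bibitem{DST} H.~Duminil-Copin, V.~Sidoravicius and V.~Tassion, \emph{Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$}, Commun. Math. Phys. \textbf{349} (2017), 47--107.

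\bibitem{DLS} F.J.~Dyson, E.H.~Lieb and B.~Simon, \emph{Phase transitions in quantum spin systems with isotropic and nonisotropic interactions}, J. Stat. Phys. \textbf{18} (1978), 335--383.

\bibitem{FXL} A.M.~Ferrenberg, J.~Xu and D.P.~Landau, \emph{Pushing the limits of Monte Carlo simulations for the three-dimensional Ising model}, Phys. Rev. E \textbf{97} (2018), 043301.

\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.H.~Lieb and B.~Simon, \emph{Phase transitions and reflection positivity. I. General theory and long range lattice models}, Commun. Math. Phys. \textbf{62} (1978), 1--34.

\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Commun. Math. Phys. \textbf{50} (1976), 79--95.

\bibitem{GSVY} A.~Galanis, D.~\v Stefankovi\v c, E.~Vigoda and L.~Yang, \emph{Ferromagnetic Potts model: refined \#BIS-hardness and related results}, SIAM J. Comput. \textbf{45} (2016), 2004--2065.

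\bibitem{Georgii} H.-O.~Georgii, \emph{Gibbs Measures and Phase Transitions}, 2nd ed., de Gruyter, Berlin, 2011.

\bibitem{GHM} H.-O.~Georgii, O.~H\"aggstr\"om and C.~Maes, \emph{The random geometry of equilibrium phases}, in: Phase Transitions and Critical Phenomena, vol.~18, Academic Press, 2001, 1--142.

\bibitem{GM} T.~Gobron and I.~Merola, \emph{First-order phase transition in Potts models with finite-range interactions}, J. Stat. Phys. \textbf{126} (2007), 507--583.

\bibitem{Grimmett} G.~Grimmett, \emph{The Random-Cluster Model}, Springer, Berlin, 2006.

\bibitem{HP} D.~Hadas and R.~Peled, \emph{Columnar order in random packings of $2\times2$ squares on the square lattice}, arXiv:2208.06913.

\bibitem{HSS} T.~Hara, G.~Slade and A.D.~Sokal, \emph{New lower bounds on the self-avoiding-walk connective constant}, J. Stat. Phys. \textbf{72} (1993), 479--517.

\bibitem{KLS} T.~Kennedy, E.H.~Lieb and B.S.~Shastry, \emph{Existence of N\'eel order in some spin-$1/2$ Heisenberg antiferromagnets}, J. Stat. Phys. \textbf{53} (1988), 1019--1030.

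\bibitem{KS} R.~Koteck\'y and S.B.~Shlosman, \emph{First-order phase transitions in large entropy lattice models}, Commun. Math. Phys. \textbf{83} (1982), 493--515.

\bibitem{LMMRS} L.~Laanait, A.~Messager, S.~Miracle-Sol\'e, J.~Ruiz and S.~Shlosman, \emph{Interfaces in the Potts model I: Pirogov--Sinai theory of the Fortuin--Kasteleyn representation}, Commun. Math. Phys. \textbf{140} (1991), 81--91.

\bibitem{MV} C.~Maes and K.~Vande Velde, \emph{The fuzzy Potts model}, J. Phys. A \textbf{28} (1995), 4261--4270.

\bibitem{Montroll} E.W.~Montroll, \emph{Random walks in multidimensional spaces, especially on periodic lattices}, J. Soc. Indust. Appl. Math. \textbf{4} (1956), 241--260.

\bibitem{Watson} G.N.~Watson, \emph{Three triple integrals}, Quart. J. Math. Oxford \textbf{10} (1939), 266--276.

\bibitem{Wu} F.Y.~Wu, \emph{The Potts model}, Rev. Mod. Phys. \textbf{54} (1982), 235--268.

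\end{thebibliography}

\end{document}
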